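\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\U}{\mathcal U}
\newcommand{\Nor}{\mathcal N}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regular MASAs in the factors of Thompson's groups]
{On regular MASAs in the II$_1$ factors of Thompson's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be one of Thompson's groups $F$, $T$, $V$, acting on the set $\D$ of dyadic rationals in $[0,1)$, and let $R$ be the hyperfinite II$_1$ factor. We prove that $L(G)\cong R^{\otimes\D}\rtimes G$. It follows that $L(G)$ has a Cartan subalgebra, and is in fact a group measure space factor. So a group factor can have a Cartan subalgebra although the group has no infinite amenable normal subgroup, and even no infinite amenable commensurated subgroup. It also follows that $T$ and $V$ are not Cartan-rigid, and that a group factor remembers neither the $C^*$-simplicity of the group nor the triviality of its amenable radical.
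\end{abstract}

\maketitle

\section{Introduction}

In this paper every von Neumann algebra has separable predual and comes with a faithful normal tracial state $\tau$. We write $\U(M)$ for the unitary group of $M$, $R$ for the hyperfinite II$_1$ factor, and $L(G)$ for the von Neumann algebra of a countable group $G$. If $A\subset M$ is a maximal abelian subalgebra (MASA), then $\Nor_M(A)=\{u\in\U(M): uAu^*=A\}$, and $\Nor_M(A)''$ is the \emph{normalizing algebra} of $A$. Following Dixmier \cite{Di}, $A$ is called
\begin{enumerate}
\item \emph{regular}, or a \emph{Cartan subalgebra}, if its normalizing algebra is $M$;
\item \emph{semi-regular} if its normalizing algebra is a factor;
\item \emph{singular} if its normalizing algebra is $A$.
\end{enumerate}

When a subalgebra of $L(G)$ comes from a subgroup, group theory controls its normalizer. Chifan \cite{Ch} proved that the normalizing algebra of a MASA always has the relative weak asymptotic homomorphism property, and used this property to compute normalizing algebras in tensor products, crossed products and group factors. By Fang, Gao and Smith \cite{FGS}, the quasi-normalizer of $L(H)$ in $L(G)$ generates the von Neumann algebra of the commensurator of $H$.

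For arbitrary MASAs the basic question is whether the group still decides if a regular one exists. There is no Cartan subalgebra in $L(G)$ when $G$ is a non-abelian free group \cite{Vo,OP}, an ICC hyperbolic group \cite{CS}, or a weakly amenable properly proximal group \cite{BIP}. These groups are also \emph{Cartan-rigid} \cite{PV1,PV2,BIP}: for each of their free ergodic probability measure preserving actions, the crossed product has only one Cartan subalgebra up to unitary conjugacy. Popa \cite{Po} has asked for a characterization of the Cartan-rigid groups. In the other direction, in all the examples known to us where $L(G)$ has a Cartan subalgebra, $G$ has an infinite amenable normal subgroup. This suggests that such a subgroup, or at least a commensurated one, is necessary.

Our main purpose is to show that it is not. Let $F<T<V$ be Thompson's groups \cite{CFP}. They act on $\D=\mathbb Z[1/2]\cap[0,1)$, and so they act on the tracial infinite tensor product $Q^{\otimes\D}$ of copies of any tracial von Neumann algebra $Q$.

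\begin{theorem}\label{main}
Let $G$ be a group with $F\le G\le V$, and let $Q$ be a tracial von Neumann algebra. There is a trace preserving isomorphism
$$Q^{\otimes\D}\rtimes G\;\cong\;(Q\ovt R)^{\otimes\D}\rtimes G .$$
In particular $L(G)\cong R^{\otimes\D}\rtimes G$.
\end{theorem}

\begin{corollary}\label{cartan}
Each of $L(F)$, $L(T)$ and $L(V)$ is the group measure space factor of a free ergodic probability measure preserving action. Each contains continuum many Cartan subalgebras, no two of which are unitarily conjugate.
\end{corollary}

The groups $T$ and $V$ are finitely presented, simple and non-amenable. Le Boudec and Wesolek \cite{LW} proved that every proper commensurated subgroup of $T$ is finite, and Le Boudec and Matte Bon \cite{LM} proved that $V$ is $C^*$-simple. To our knowledge these are the first infinite groups with trivial amenable radical whose factors are shown to have a Cartan subalgebra. The theorem also gives the following.

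\begin{corollary}\label{groups}
Let $G$ be $T$ or $V$.
\begin{enumerate}
\item $G$ is not Cartan-rigid.
\item $L(G)\cong L(H\wr_{\D}G)$ for every countably infinite amenable ICC group $H$, where $H\wr_{\D}G=H^{(\D)}\rtimes G$. Hence neither $C^*$-simplicity nor triviality of the amenable radical is an invariant of the group factor.
\end{enumerate}
\end{corollary}

The closest earlier result is Jolissaint's theorem \cite{Jol} that $L(F)\cong L(F)\ovt R$. That isomorphism has no analogue for $T$ and $V$, which are not inner amenable \cite{HO}, so that their factors have no non-trivial central sequences. Theorem \ref{main} says that they nevertheless absorb one copy of $R$ at every dyadic point simultaneously. Our proof uses no information about the amenability problem for $F$.

Here is the idea. We choose a unitary $v$ that exchanges a matrix subalgebra of the copy of $R$ at $0$ with a matrix subalgebra of $L(F)$. Making this exchange at all dyadic points defines an endomorphism $\lambda_v$ of the larger crossed product. If $v$ is almost invariant under the rescaling $x\mapsto x/2$, then $\lambda_v$ hardly moves the group unitaries. To obtain an automorphism, we produce $v$ by a differential equation. The difficulty is that the resulting flow also moves the matrix algebra that we are aiming at. We place that algebra at the first run of $m$ heads in a sequence of coin tosses. This choice is invariant under rescaling up to $O(2^{-m/2})$, and it amplifies perturbations only by a factor $O(\sqrt m)$.

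Several ingredients come from elsewhere. The maps $\lambda_v$ and their composition rule are modelled on Cuntz's description of the endomorphisms of $\mathcal O_n$ \cite{Cu}. They are also an instance of Jones's method of substituting an operator for each caret of a tree \cite{Jon}, which Brothier \cite{Br} applied to wreath products over $\D$. The last step is the approximate intertwining argument that goes back to McDuff \cite{McD} and Elliott; see \cite[Section 2.3]{Ro}. As we understand it, absorbing a generator by flows that barely move the other generators is also the strategy of the recently announced isomorphism of the free group factors \cite{OAI}. We use no result from that work. The first run of heads is the usual marker of ergodic theory, and its stability under noise is of the same kind as that of the tribes function of Ben-Or and Linial \cite{BL}.

\medskip

Two sections follow. In Section 2 we prove Theorem \ref{main}. In Section 3 we compute the normalizing algebras of the MASAs of $L(G)$ that the theorem provides, and we deduce the corollaries.

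\section{An absorption theorem for the factors of Thompson's groups}

We begin with notation and some elementary facts. A \emph{standard interval} is an interval $I=[a2^{-n},(a+1)2^{-n})\subset[0,1)$ with $a,n\ge0$ integers. Let $\kappa_I:[0,1)\to I$ be the increasing affine bijection. Two standard intervals are either nested or disjoint. For $x\in\D$, let $I_x$ be the largest standard interval with left endpoint $x$. Thus $I_0=[0,1)$, and if $y$ is the midpoint of a standard interval $I$, then $I_y$ is the right half of $I$.

A \emph{partition} will mean a finite partition of $[0,1)$ into standard intervals. We identify it with the set $t\subset\D$ of their left endpoints. Any two partitions have a common refinement, and every refinement is obtained by repeatedly halving intervals. The group $V$ consists of the bijections of $[0,1)$ that map the intervals of one partition onto those of another by increasing affine maps. The subgroups $F$ and $T$ consist of the elements that preserve the order and the cyclic order, respectively. Every $g\ne e$ in $V$ moves infinitely many points of $\D$. The group $F$ is torsion-free and ICC.

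Fix $G$ and $Q$ as in Theorem \ref{main}, and put
$$M=(Q\ovt R)^{\otimes\D}\rtimes G,\qquad N=Q^{\otimes\D}\rtimes G,\qquad P=R^{\otimes\D}\rtimes F .$$
Both $N$ and $P$ are subalgebras of $M$ containing $L(F)$. We write $u_g$ for the canonical unitaries, and $c^{(x)}$ for the copy of $c\in Q\ovt R$ at the point $x$. Distances are measured in $\|\cdot\|_2$.

A \emph{monomial} is an element $a=cu_g$ in which $c$ is supported in a finite set, that is, $c\in(Q\ovt R)^{\otimes S}$ for some finite $S\subset\D$. The monomials span a weakly dense $*$-subalgebra $M_0$ of $M$. Those that lie in $N$ or in $P$ span weakly dense $*$-subalgebras $N_0$ and $P_0$. A partition $t$ is \emph{adapted} to $cu_g$ if $g$ maps each interval of $t$ affinely onto a standard interval, so that $gt$ is a partition, and if $c$ is supported in $gt$. Adapted partitions exist, and their refinements are adapted.

For a standard interval $I$ and $f\in F$, let $f_I\in F$ equal $\kappa_If\kappa_I^{-1}$ on $I$ and the identity elsewhere. The formulas
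$$\iota_I(u_f)=u_{f_I},\qquad \iota_I(r^{(x)})=r^{(\kappa_I(x))}\quad(r\in R)$$
define a unital trace preserving endomorphism $\iota_I$ of $P$. We abbreviate
$$\iota_x=\iota_{I_x},\qquad \theta=\iota_{[0,1/2)},\qquad j_n=\iota_{[2^{-n-1},2^{-n})}\quad(n\ge0).$$
The following properties can be read off on monomials.

\begin{proposition}\label{facts}
Let $I$ and $J$ be standard intervals, and let $x$ be the left endpoint of $I$.
\begin{enumerate}
\item[a.] $\iota_I\iota_J=\iota_{\kappa_I(J)}$, and in particular $\theta j_n=j_{n+1}$. Also $\iota_I(L(F))\subset L(F)$ and $\iota_I(r^{(0)})=r^{(x)}$.
\item[b.] If $J_1,\dots,J_n$ are disjoint standard intervals, then the algebras $\iota_{J_i}(P)$ commute, and $\tau(\iota_{J_1}(a_1)\cdots\iota_{J_n}(a_n))=\tau(a_1)\cdots\tau(a_n)$.
\item[c.] $\iota_I(P)$ commutes with $(Q\ovt R)^{(y)}$ for $y\notin I$, and with $Q^{(x)}$.
\item[d.] If $g\in G$ maps $I$ affinely onto $J$, then $\Ad u_g\circ\iota_I=\iota_J$.
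\end{enumerate}
\end{proposition}

\begin{definition}
For $v\in P$ and a partition $t=\{0=x_1<x_2<\dots<x_n\}$, put
$$v_t=\iota_{x_1}(v)\,\iota_{x_2}(v)\cdots\iota_{x_n}(v).$$
For $v\in\U(P)$, a monomial $cu_g$ and a partition $t$ adapted to it, put
\begin{equation}\label{def}
\lambda_v(cu_g)=v_{gt}\,cu_g\,v_t^* .
\end{equation}
\end{definition}

The main result of this section is the following more precise form of Theorem \ref{main}.

\begin{theorem}\label{absorb}
There are trace preserving automorphisms $\alpha_l$ of $M$ such that
$$\|\alpha_l(a)-a\|_2\to0\quad(a\in N),\qquad \dist(\alpha_l(b),N)\to0\quad(b\in M).$$
Moreover, there is a trace preserving isomorphism of $N$ onto $M$.
\end{theorem}

The proof occupies the rest of the section. We first study the maps $\lambda_v$.

\begin{lemma}\label{endo}
For every $v\in\U(P)$, formula \eqref{def} defines a unital trace preserving $*$-endomorphism $\lambda_v$ of $M$, and $\lambda_v(P)\subset P$.
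\end{lemma}

\begin{proof}
Let $y$ be the midpoint of an interval of $t$. If $x\in t$ and $x>y$, then $I_x$ is disjoint from $I_y$. Hence
\begin{equation}\label{halve}
v_{t\cup\{y\}}=v_t\,\iota_y(v).
\end{equation}
Suppose that $t$ is adapted to $cu_g$. Then $gy$ is the midpoint of an interval of $gt$, the element $g$ maps $I_y$ affinely onto $I_{gy}$, and $I_{gy}$ contains no point of $gt$. Parts c and d of Proposition \ref{facts} give
$$\iota_{gy}(v)\,cu_g\,\iota_y(v)^*=c\,\iota_{gy}(v)u_g\iota_y(v)^*=cu_g .$$
So the right side of \eqref{def} is unchanged when $t$ is refined. It is therefore independent of $t$, and it defines a linear map on $M_0$.

Given monomials $a=cu_g$ and $a'=c'u_{g'}$, choose $t$ adapted to $a'$ and so fine that $g't$ is adapted to $a$. Then $t$ is adapted to $aa'$, and
$$\lambda_v(a)\lambda_v(a')=v_{gg't}\,a\,v_{g't}^*\,v_{g't}\,a'\,v_t^*=\lambda_v(aa').$$
If $t$ is adapted to $a$, then $gt$ is adapted to $a^*$, which gives $\lambda_v(a^*)=\lambda_v(a)^*$. Thus $\lambda_v:M_0\to M$ is a unital $*$-homomorphism.

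Consider the trace $\varphi=\tau\circ\lambda_v$ on $M_0$. If $c$ is finitely supported, then $\lambda_v(c)$ is a unitary conjugate of $c$, so $\varphi(c)=\tau(c)$. Now let $g\neq e$. Choose $x$ outside a finite set supporting $c$, with $gx\ne x$. Let $q_1,\dots,q_n\in R$ be projections of trace $1/n$ with sum $1$. Then $q=\sum_iq_i^{(x)}q_i^{(gx)}$ is a projection of trace $1/n$, and
$$|\varphi(cu_g)|=\Big|\sum_i\varphi\big(q_i^{(x)}cu_gq_i^{(x)}\big)\Big|=|\varphi(cqu_g)|\le\|c\|/n .$$
Hence $\varphi(cu_g)=0$, and $\varphi=\tau$. A trace preserving $*$-homomorphism on $M_0$ extends normally to $M$. Finally, $\lambda_v(P_0)\subset P$ by \eqref{def}.
\end{proof}

\begin{lemma}\label{rules}
Let $v,w\in\U(P)$, $a\in P$, $r\in R$ and $n\ge 0$. Then:
\begin{enumerate}
\item $\lambda_v\circ\lambda_w=\lambda_{\lambda_v(w)v}$ on $M$, and $\lambda_1=\mathrm{id}$;
\item $\lambda_v(j_n(a))=v\,j_n(\lambda_v(a))\,v^*$ and $\lambda_v(r^{(0)})=vr^{(0)}v^*$;
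\item $\lambda_v(\theta(a))=u\,\theta(\lambda_v(a))\,u^*$, where $u=v\theta(v)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be a partition and $x\in t$. Write $v_{<x}$ for the product of the $\iota_y(v)$ over $y\in t$ with $y<x$, in increasing order. We claim that
\begin{equation}\label{local}
\lambda_v(\iota_x(a))=v_{<x}\,\iota_x(\lambda_v(a))\,v_{<x}^*\qquad(a\in P).
\end{equation}
We may assume that $a=cu_f$ is a monomial. The interval $I_x$ is a union of intervals of $t$. Refining $t$ inside $I_x$ does not change $v_{<x}$, so we may assume that $t\cap I_x=\kappa_{I_x}(t')$ with $t'$ adapted to $a$. Then $t$ is adapted to $\iota_x(a)$. For each $y\in\D$, the map $\kappa_{I_x}$ sends $I_y$ onto $I_{\kappa_{I_x}(y)}$. Therefore
$$v_t=v_{<x}\,\iota_x(v_{t'})\,v',\qquad v_{f_{I_x}t}=v_{<x}\,\iota_x(v_{ft'})\,v',$$
where $v'$ is the product over the points of $t$ to the right of $I_x$. Since $v'$ commutes with $\iota_x(P)$, this proves \eqref{local}.

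Apply \eqref{local} with $a=w$ at each point of $t$. The product telescopes, and we get
$$\lambda_v(w_t)\,v_t=(\lambda_v(w)v)_t .$$
Together with \eqref{def} this gives (1).

The first formula in (2) is \eqref{local} for $t=\{0,2^{-n-1},2^{-n},\dots,2^{-1}\}$ and $x=2^{-n-1}$. The second is \eqref{def} for $t=\{0\}$.

For (3), let $t$ be adapted to a monomial $a=cu_f$. The partition $t'=\frac12t\cup\{\frac12\}$ is adapted to $\theta(a)$, and
$$v_{t'}=v\theta(v)^*\,\theta(v_t)\,j_0(v).$$
The same formula holds with $ft$ in place of $t$. Since $j_0(v)$ commutes with $\theta(P)$, (3) follows.
\end{proof}

The next lemma explains why we want $v$ to be almost fixed by $\theta$.

\begin{lemma}\label{small}
For $v\in\U(P)$ put $\delta(v)=\|v-\theta(v)\|_2$.
\begin{enumerate}
\item For each $a\in N_0$ there is a constant $C_a$ such that $\|\lambda_v(a)-a\|_2\le C_a\delta(v)$ for all $v$. Consequently, for each $a\in N$ we have $\|\lambda_v(a)-a\|_2\to0$ as $\delta(v)\to0$.
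\item For each $x\in\D$ there is a constant $C_x$ such that, for all $v$ and all $r\in R$ with $\|r\|\le1$,
$$\dist(\lambda_v(r^{(x)}),L(F))\le\dist(vr^{(0)}v^*,L(F))+C_x\delta(v).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde v_t$ be the product of the commuting unitaries $\iota_I(v)$, where $I$ runs over the intervals of the partition $t$. If $y$ is the midpoint of one such interval $I$, then
$$\tilde v_{t\cup\{y\}}=\tilde v_t\,\iota_I(v^*\theta(v))\,\iota_y(v).$$
Comparing with \eqref{halve}, we get $\|v_t-\tilde v_t\|_2\le|t|\,\delta(v)$ by induction. If $t$ is adapted to $cu_g$, then $u_g\tilde v_tu_g^*=\tilde v_{gt}$ by Proposition \ref{facts}d. Hence
$$\|\lambda_v(cu_g)-\tilde v_{gt}\,c\,\tilde v_{gt}^*\,u_g\|_2\le2|t|\,\|c\|\,\delta(v).$$
If $cu_g\in N_0$, then $\tilde v_{gt}$ commutes with $c$ by Proposition \ref{facts}c. This proves the estimate in (1). The convergence for $a\in N$ follows because every $\lambda_v$ is isometric for $\|\cdot\|_2$.

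For (2), take $g=e$, $c=r^{(x)}$ and a partition $t$ containing $x$. Let $I$ be the interval of $t$ that starts at $x$. Then $\tilde v_tc\tilde v_t^*=\iota_I(vr^{(0)}v^*)$, and $\iota_I$ maps $L(F)$ into $L(F)$.
\end{proof}

Nothing so far ensures that $\lambda_v$ is surjective. Flows provide a supply of unitaries for which it is.

\begin{lemma}\label{flow}
Let $h=h^*\in P_0$. There is a norm differentiable path $v:\mathbb R\to\U(P)$ with
\begin{equation}\label{ode}
\dot v(s)=i\,\lambda_{v(s)}(h)\,v(s),\qquad v(0)=1 .
\end{equation}
Every $\lambda_{v(s)}$ is an automorphism of $M$, and $\delta(v(s))\le|s|\,\|h-\theta(h)\|_2$.
\end{lemma}

\begin{proof}
Write $h$ as a finite sum of monomials $c_ku_{f_k}$, with adapted partitions $t_k$. For arbitrary $v\in P$, let $H(v)$ be the self-adjoint part of $\sum_kv_{f_kt_k}c_ku_{f_k}v_{t_k}^*$. The map $H$ is Lipschitz for the operator norm on bounded sets, and $H(v)=\lambda_v(h)$ when $v$ is unitary. So the equation $\dot v=iH(v)v$ has unique local solutions in the Banach space $P$. Along a solution $v^*v$ is constant. As $P$ is finite, the solution with $v(0)=1$ consists of unitaries. In particular it stays bounded, and so it exists for all time.

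Fix $s$ and put $w(s')=\lambda_{v(s)}(v(s'))\,v(s)$. By Lemma \ref{rules}(1),
$$\dot w(s')=i\,\lambda_{v(s)}\big(\lambda_{v(s')}(h)\big)\,w(s')=i\,\lambda_{w(s')}(h)\,w(s'),$$
and $w(0)=v(s)$. Uniqueness gives $w(s')=v(s+s')$, and hence $\lambda_{v(s)}\lambda_{v(s')}=\lambda_{v(s+s')}$. Thus $\lambda_{v(-s)}$ is the inverse of $\lambda_{v(s)}$.

Finally let $u=v\theta(v)^*$, where $v=v(s)$. By Lemma \ref{rules}(3),
$$\dot u=i\lambda_v(h)u-iu\,\theta(\lambda_v(h))=i\,\lambda_v(h-\theta(h))\,u .$$
So $\|\dot u\|_2=\|h-\theta(h)\|_2$. Since $\delta(v)=\|u-1\|_2$, the estimate follows.
\end{proof}

We now construct the matrix algebras with which the exchange will be made. Fix an integer $m\ge1$, and let $p\in P$ be a projection of trace $1/2$. By Proposition \ref{facts}b, the projections $j_0(p),j_1(p),\dots$ commute and can be regarded as independent fair random bits. Let $\nu$ be the least $n\ge0$ such that
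$$j_n(p)=j_{n+1}(p)=\dots=j_{n+m-1}(p)=1 .$$
It is finite almost surely. Let $e_n=e_n(p)$ be the projection corresponding to the event $\{\nu=n\}$. Then $\sum_ne_n=1$ and $\tau(e_0)=2^{-m}$. Each $e_n$ is a polynomial, not depending on $p$, in $j_0(p),\dots,j_{n+m-1}(p)$. For $z\in P$ define
$$\phi_{m,p}(z)=\sum_{n\ge0}e_n\,j_n(z)\in L^2(P).$$
The terms of this series are orthogonal, and the squares of their norms add up to at most $\|z\|^2$.

\begin{lemma}\label{select}
The restriction of $\phi_{m,p}$ to $\{p\}'\cap P$ is a unital $*$-homomorphism into $P$. Let $z\in\{p\}'\cap P$ with $\|z\|\le1$. Then:
\begin{enumerate}
\item $\|\phi_{m,p}(z)-\theta(\phi_{m,p}(z))\|_2\le2\cdot2^{-m/2}$;
\item for every projection $p'\in P$ of trace $1/2$ and every $z'\in P$,
$$\|\phi_{m,p'}(z')-\phi_{m,p}(z)\|_2\le\sqrt2\,\|z'-z\|_2+2\sqrt{2m}\,\|p'-p\|_2 ;$$
\item $\lambda_v(\phi_{m,p}(z))=v\,\phi_{m,\lambda_v(p)}(\lambda_v(z))\,v^*$ for every $v\in\U(P)$.
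\end{enumerate}
\end{lemma}

\begin{proof}
If $z$ commutes with $p$, then $j_n(z)$ commutes with every $e_k$. This gives the first assertion. Part (3) follows from Lemma \ref{rules}(2).

We have $e_{n+1}=(1-e_0)\theta(e_n)$, and therefore
$$\phi_{m,p}(z)-\theta(\phi_{m,p}(z))=e_0\big(j_0(z)-\theta(\phi_{m,p}(z))\big).$$
Since $\|e_0\|_2=2^{-m/2}$, this proves (1).

For (2), write $e'_n=e_n(p')$. We can factor $e'_n=j_n(p')d_n$, where $d_n$ is a projection in the algebra generated by the $j_k(p')$ with $k\ne n$. Then $\tau(d_n)=2\tau(e'_n)$, so for every $b\in P$,
\begin{equation}\label{first}
\|\phi_{m,p'}(b)\|_2^2=\sum_n\tau(d_n)\,\tau(p'bb^*)\le2\|b\|_2^2 .
\end{equation}
Applied to $b=z'-z$, this reduces (2) to the case $z'=z$.

Put $W=\sum_ne'_ne_n$, which is a contraction, and $\rho=1-\sum_n\tau(e_ne'_n)$. In the two sums
$$1-W=\sum_ne'_n(1-e_n),\qquad \phi_{m,p'}(z)-W\phi_{m,p}(z)=\sum_ne'_n(1-e_n)j_n(z)$$
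the terms are orthogonal, and $\sum_n\|e'_n(1-e_n)\|_2^2=\rho$. So both sums have $2$-norm at most $\sqrt\rho$. As $\|\phi_{m,p}(z)\|\le1$, we obtain
\begin{equation}\label{second}
\|\phi_{m,p'}(z)-\phi_{m,p}(z)\|_2\le2\sqrt\rho .
\end{equation}

Although $p$ and $p'$ need not commute, $\rho$ is a classical probability. Indeed, let $\eta=\|p-p'\|_2^2$. Then
$$\tau(pp')=\tau((1-p)(1-p'))=\frac{1-\eta}2,\qquad \tau(p(1-p'))=\tau((1-p)p')=\frac\eta2 .$$
Take a sequence of independent fair bits. Form a second sequence by flipping each bit with probability $\eta$, independently of the other flips and of the first sequence. Let $\nu$ and $\nu'$ be the starting points of the first runs of $m$ ones in the two sequences. Expanding $e_n$ and $e_n'$ over cylinder sets and using Proposition \ref{facts}b, we get $\tau(e_ne'_n)=\mathbb P(\nu=\nu'=n)$. Thus $\rho=\mathbb P(\nu\ne\nu')$.

If $\nu<\nu'$, then one of the $m$ bits in positions $\nu,\dots,\nu+m-1$ was flipped. This has probability at most $m\eta$. The joint law of the two sequences is symmetric, so $\rho\le2m\eta$. With \eqref{first} and \eqref{second}, this proves (2).
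\end{proof}

\begin{proposition}\label{swap}
Let $(r_{ab})_{a,b=1}^k$ be matrix units in $R$ with $\sum_ar_{aa}=1$, and let $\varepsilon>0$. There is $v\in\U(P)$ such that $\lambda_v$ is an automorphism of $M$, $\delta(v)<\varepsilon$, and
$$\dist(vr_{ab}^{(0)}v^*,L(F))<\varepsilon\qquad\text{for all }a,b.$$
\end{proposition}

\begin{proof}
Fix $f\ne e$ in $F$ supported in $[0,1/2)$. Then $u_f$ is a Haar unitary. Let $p$ be its spectral projection for the upper half circle, so that $\tau(p)=1/2$. In the Fourier expansion $p=\sum_nc_nu_f^n$ we have $|c_n|\le1/|n|$ for $n\neq0$. Cutting this series at $|n|=m^2$ shows that every unital trace preserving endomorphism $\alpha$ of $M$ satisfies
\begin{equation}\label{holder}
\|\alpha(p)-p\|_2\le2m^2\,\|\alpha(u_f)-u_f\|_2+3/m\qquad(m\ge1).
\end{equation}
Choose matrix units $(z_{ab})_{a,b=1}^k$ with $\sum_az_{aa}=1$ in the II$_1$ factor $j_0(L(F))$. They commute with $p$. The data $k$, $f$, $p$ and $z_{ab}$ now stay fixed, and we let $m\to\infty$.

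The elements $\phi_{m,p}(z_{ab})$ are matrix units in $L(F)$, and they commute with $R^{(0)}$. Hence
$$S_m=\sum_{a,b}r_{ab}^{(0)}\,\phi_{m,p}(z_{ba})$$
is a self-adjoint unitary in $P$, and
\begin{equation}\label{flip}
S_m\,r_{ab}^{(0)}\,S_m=\phi_{m,p}(z_{ab})\in L(F).
\end{equation}
Since $\theta$ fixes $R^{(0)}$, Lemma \ref{select}(1) gives $\|S_m-\theta(S_m)\|_2\le2k^2\,2^{-m/2}$. Choose $h_m=h_m^*\in P_0$ with $\|h_m-\frac\pi2S_m\|_2\le2^{-m/2}$, and let $v_m(s)$ be the path that Lemma \ref{flow} associates with $h_m$. Then
\begin{equation}\label{deltam}
\delta(v_m(s))\le(\pi k^2+2)\,2^{-m/2}\qquad(0\le s\le1).
\end{equation}

Write $\alpha_{m,s}=\lambda_{v_m(s)}$. All the limits below are uniform in $s\in[0,1]$. By \eqref{deltam} and Lemma \ref{small}(1),
$$\|\alpha_{m,s}(z_{ab})-z_{ab}\|_2\to0,\qquad \|\alpha_{m,s}(u_f)-u_f\|_2=O(2^{-m/2}).$$
Then \eqref{holder} gives $\sqrt m\,\|\alpha_{m,s}(p)-p\|_2\to0$. By Lemma \ref{rules}(2) and Lemma \ref{select}(3),
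$$v_m(s)^*\,\alpha_{m,s}(S_m)\,v_m(s)=\sum_{a,b}r_{ab}^{(0)}\,\phi_{m,\alpha_{m,s}(p)}\big(\alpha_{m,s}(z_{ba})\big).$$
By Lemma \ref{select}(2), the distance from the right side to $S_m$ tends to $0$. Since $\alpha_{m,s}$ is isometric for $\|\cdot\|_2$, it follows that
$$\Delta_m(s)=v_m(s)^*\,\alpha_{m,s}(h_m)\,v_m(s)-\tfrac\pi2S_m$$
satisfies $\|\Delta_m(s)\|_2\to0$. Equation \eqref{ode} gives
$$\frac d{ds}\Big(v_m(s)\,e^{-i\pi sS_m/2}\Big)=i\,v_m(s)\,\Delta_m(s)\,e^{-i\pi sS_m/2}.$$
Integrating over $[0,1]$ and using $e^{i\pi S_m/2}=iS_m$, we get $\|v_m(1)-iS_m\|_2\to0$. By \eqref{flip}, \eqref{deltam} and Lemma \ref{flow}, the unitary $v=v_m(1)$ has all the required properties once $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
Write $R$ as the weak closure of an increasing union of unital matrix subalgebras, and apply Proposition \ref{swap} to each of them. We obtain $v_l\in\U(P)$ such that $\alpha_l=\lambda_{v_l}$ is an automorphism, $\delta(v_l)\to0$, and $\dist(v_lr^{(0)}v_l^*,L(F))\to0$ for every $r\in R$. By Lemma \ref{small}(1), $\|\alpha_l(a)-a\|_2\to0$ for all $a\in N$.

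The set of $b\in M$ with $\|\alpha_l(b)-E_N(\alpha_l(b))\|_2\to0$ is a $*$-subalgebra of $M$ that is closed for $\|\cdot\|_2$. It contains $N$. By Lemma \ref{small}(2), it contains every $R^{(x)}$. Hence it equals $M$, which proves the first assertion.

Let $(a_i)$ and $(b_i)$ be $\|\cdot\|_2$-dense sequences in the unit balls of $N$ and $M$. We construct trace preserving automorphisms $\gamma_n$ of $M$ and increasing finite sets $\mathcal F_n\subset N$, starting from $\gamma_0=\mathrm{id}$ and $\mathcal F_0=\emptyset$. Given $\gamma_{n-1}$ and $\mathcal F_{n-1}$, choose $\alpha$ among the $\alpha_l$ so that
$$\|\alpha(a)-a\|_2<2^{-n}\quad(a\in\mathcal F_{n-1}),\qquad \dist(\alpha(\gamma_{n-1}^{-1}(b_i)),N)<2^{-n}\quad(i\le n).$$
Put $\gamma_n=\gamma_{n-1}\alpha^{-1}$ and $a_{n,i}=E_N(\gamma_n^{-1}(b_i))$. Let $\mathcal F_n$ consist of $\mathcal F_{n-1}$, $a_n$ and $a_{n,1},\dots,a_{n,n}$. Then
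$$\|\gamma_n(a)-\gamma_{n-1}(a)\|_2<2^{-n}\quad(a\in\mathcal F_{n-1}),\qquad \|\gamma_n(a_{n,i})-b_i\|_2<2^{-n}\quad(i\le n).$$
By the first inequality, $\gamma(a)=\lim_n\gamma_n(a)$ exists for every $a_i$, and hence for every $a\in N$. The map $\gamma:N\to M$ is a unital trace preserving $*$-homomorphism, so its range is a von Neumann subalgebra. The two inequalities together give $\|\gamma(a_{n,i})-b_i\|_2\le2^{1-n}$ for all $n\ge i$. Thus the range contains every $b_i$, and $\gamma$ is onto.
\end{proof}

\section{Applications}

Throughout this section $F\le G\le V$. By Theorem \ref{main}, each MASA of $R$ gives an abelian subalgebra of $L(G)$. We compute its normalizing algebra with Chifan's tensor product formula \cite[Corollary 1.2]{Ch}. It states that, for countably many MASAs $B_i$ in II$_1$ factors $M_i$, the normalizing algebra of the MASA $\overline\bigotimes_iB_i$ in $\overline\bigotimes_iM_i$ is $\overline\bigotimes_i\Nor_{M_i}(B_i)''$.

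\begin{proposition}\label{normalizer}
Let $B\subset R$ be a MASA. Then $A=B^{\otimes\D}$ is a MASA of $M=R^{\otimes\D}\rtimes G\cong L(G)$, and
$$\Nor_M(A)''=\big(\Nor_R(B)''\big)^{\otimes\D}\rtimes G .$$
In particular, $A$ is a Cartan subalgebra of $M$ if and only if $B$ is a Cartan subalgebra of $R$.
\end{proposition}

\begin{proof}
Write $\sigma_g=\Ad u_g$. Let $w=\sum_gw_gu_g$ be a unitary that normalizes $A$, and let $\gamma=\Ad w|_A$. Comparing coefficients gives
$$w_g\,\sigma_g(a)=\gamma(a)\,w_g\qquad(a\in A,\ g\in G).$$

Suppose first that $\gamma=\mathrm{id}$, and let $g\ne e$. Take $b\in\U(B)$ with $\tau(b)=0$, and distinct points $x_n\in\D$ with $gx_n\ne x_n$. Approximating $w_g$ by finitely supported elements, we get
$$\|w_g\|_2^2=\langle w_gb^{(gx_n)},b^{(x_n)}w_g\rangle\to0 .$$
So $w\in A'\cap R^{\otimes\D}=A$, and $A$ is a MASA of $M$.

For general $\gamma$, the relation above shows that $w_g^*w_g$ and $w_gw_g^*$ lie in $A$, and that the polar part of $w_g$ lies in the normalizing groupoid of $A$ in $R^{\otimes\D}$. By Dye's theorem \cite{Dy}, such a partial isometry is the product of a normalizing unitary and a projection of $A$. Chifan's formula now gives $w_g\in(\Nor_R(B)'')^{\otimes\D}$ for all $g$. This proves one inclusion. The other holds because $A$ is normalized by every $u_g$ and by every $u^{(x)}$ with $u\in\Nor_R(B)$.
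\end{proof}

\begin{lemma}\label{distinct}
Let $Q$ be a tracial von Neumann algebra, and let $B_1\ne B_2$ be MASAs of $R$. Then the subalgebras $A_i=(Q\ovt B_i)^{\otimes\D}$ are not unitarily conjugate in $M=(Q\ovt R)^{\otimes\D}\rtimes G$.
\end{lemma}

\begin{proof}
Choose $b\in\U(B_1)$ outside $B_2$, so that $\kappa=\|E_{B_2}(b)\|_2<1$. Let $D_1,D_2,\dots$ be disjoint subsets of $\D$ with $|D_n|=n$, and put $b_n=\prod_{x\in D_n}b^{(x)}\in\U(A_1)$. For finitely supported $c,c'$, for $g,g'\in G$ and for large $n$, we have
$$\|E_{A_2}(u_gc\,b_n\,c'u_{g'})\|_2\le\|c\|\,\|c'\|\,\kappa^n .$$
By density, $\|E_{A_2}(wb_nw^*)\|_2\to0$ for every $w\in\U(M)$. Hence $wA_1w^*\neq A_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cartan}]
Write $R=L^\infty(Y)\rtimes\mathbb Z$ for an irrational rotation of the circle $Y$. By Theorem \ref{main},
$$L(G)\cong R^{\otimes\D}\rtimes G=L^\infty(Y^{\D})\rtimes(\mathbb Z\wr_{\D}G).$$
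The subgroup $\mathbb Z^{(\D)}$ acts freely and ergodically on $Y^{\D}$. Consider an element of $\mathbb Z\wr_{\D}G$ whose image $g\in G$ is non-trivial, and choose $x$ with $gx\ne x$. At any fixed point of this element, the coordinate at $gx$ is a prescribed rotation of the coordinate at $x$. So its fixed points form a null set. The action is therefore essentially free and ergodic.

The Cartan subalgebra $L^\infty(Y)$ has continuum many distinct unitary conjugates $B$ in $R$. By Proposition \ref{normalizer} and Lemma \ref{distinct}, the algebras $B^{\otimes\D}$ are Cartan subalgebras, and no two of them are unitarily conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
(1) The action of $G$ on $X=[0,1]^{\D}$, with the product of Lebesgue measures, is essentially free. It is ergodic because $G$ acts transitively on the infinite set $\D$. Theorem \ref{main} with $Q=L^\infty[0,1]$ gives
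$$L^\infty(X)\rtimes G\cong(Q\ovt R)^{\otimes\D}\rtimes G=L^\infty(X\times Y^{\D})\rtimes(\mathbb Z\wr_{\D}G).$$
The last action is essentially free, so $(Q\ovt L^\infty(Y))^{\otimes\D}$ is a Cartan subalgebra. For $u\in\U(R)$, the automorphism $(\mathrm{id}\otimes\Ad u)^{\otimes\D}$ extends to the crossed product. Hence $(Q\ovt B)^{\otimes\D}$ is a Cartan subalgebra for every unitary conjugate $B$ of $L^\infty(Y)$. By Lemma \ref{distinct}, $L^\infty(X)\rtimes G$ has continuum many Cartan subalgebras up to unitary conjugacy.

(2) By Connes' theorem \cite{Co}, $L(H)\cong R$. Therefore
$$L(H\wr_{\D}G)=L(H)^{\otimes\D}\rtimes G\cong L(G).$$
The group $H\wr_{\D}G$ has the infinite amenable normal subgroup $H^{(\D)}$, so it is not $C^*$-simple. On the other hand, $T$ and $V$ have trivial amenable radical, and $V$ is $C^*$-simple \cite{LM}.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
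\item The isomorphism in Theorem \ref{main} is a limit, and the proof gives no control on the Fourier expansions of the elements of the resulting Cartan subalgebras. We do not know whether $L(T)$ has a Cartan subalgebra generated by elements of the group algebra $\mathbb C[T]$.
\item Corollary \ref{groups} shows that a characterization of Cartan-rigid groups must involve more than the absence of infinite amenable normal or commensurated subgroups. It does not contradict the conjecture of Popa and Vaes \cite{Po} that a group with a non-zero $\ell^2$-Betti number is Cartan-rigid, since all $\ell^2$-Betti numbers of Thompson's groups vanish.
\end{enumerate}
\end{remark}

\begin{thebibliography}{McD}

\bibitem[BL]{BL} M. Ben-Or and N. Linial, \emph{Collective coin flipping}, in: Randomness and Computation, Adv. Comput. Res. 5 (1989), 91--115.

\bibitem[BIP]{BIP} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 445--482.

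\bibitem[Br]{Br} A. Brothier, \emph{Haagerup property for wreath products constructed with Thompson's groups}, Groups Geom. Dyn. 17 (2023), 671--718.

\bibitem[CFP]{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem[Ch]{Ch} I. Chifan, \emph{On the normalizing algebra of a MASA in a II$_1$ factor}, arXiv preprint, 2006.

\bibitem[CS]{CS} I. Chifan and T. Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 1--33.

\bibitem[Co]{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976), 73--115.

\bibitem[Cu]{Cu} J. Cuntz, \emph{Automorphisms of certain simple $C^*$-algebras}, in: Quantum Fields -- Algebras, Processes, Springer, 1980, 187--196.

\bibitem[Di]{Di} J. Dixmier, \emph{Sous-anneaux ab\'eliens maximaux dans les facteurs de type fini}, Ann. of Math. 59 (1954), 279--286.

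\bibitem[Dy]{Dy} H. A. Dye, \emph{On groups of measure preserving transformations. II}, Amer. J. Math. 85 (1963), 551--576.

\bibitem[FGS]{FGS} J. Fang, M. Gao and R. R. Smith, \emph{The relative weak asymptotic homomorphism property for inclusions of finite von Neumann algebras}, Internat. J. Math. 22 (2011), 991--1011.

\bibitem[HO]{HO} U. Haagerup and K. K. Olesen, \emph{Non-inner amenability of the Thompson groups $T$ and $V$}, J. Funct. Anal. 272 (2017), 4838--4852.

\bibitem[Jol]{Jol} P. Jolissaint, \emph{Central sequences in the factor associated with Thompson's group $F$}, Ann. Inst. Fourier 48 (1998), 1093--1106.

\bibitem[Jon]{Jon} V. F. R. Jones, \emph{Some unitary representations of Thompson's groups $F$ and $T$}, J. Comb. Algebra 1 (2017), 1--44.

\bibitem[LM]{LM} A. Le Boudec and N. Matte Bon, \emph{Subgroup dynamics and $C^*$-simplicity of groups of homeomorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 557--602.

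\bibitem[LW]{LW} A. Le Boudec and P. Wesolek, \emph{Commensurated subgroups in tree almost automorphism groups}, Groups Geom. Dyn. 13 (2019), 1--30.

\bibitem[McD]{McD} D. McDuff, \emph{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. 21 (1970), 443--461.

\bibitem[OAI]{OAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[OP]{OP} N. Ozawa and S. Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010), 713--749.

\bibitem[Po]{Po} S. Popa, \emph{Some open problems in W$^*$-rigidity}, problem list, Paris, June 2013.

\bibitem[PV1]{PV1} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014), 141--198.

\bibitem[PV2]{PV2} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014), 215--239.

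\bibitem[R\o]{Ro} M. R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, in: Encyclopaedia Math. Sci. 126, Springer, 2002, 1--145.

\bibitem[Vo]{Vo} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory. III. The absence of Cartan subalgebras}, Geom. Funct. Anal. 6 (1996), 172--199.

\end{thebibliography}

\end{document}
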